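\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{\texttt{Claim}}
\makeatletter
\@addtoreset{claim}{section}
\makeatother
\numberwithin{equation}{section}

\title[Compactness without area bounds]{Compactness of Anisotropic and Capillary Surfaces with Bounded Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the area, boundary length and total curvature of an embedded critical point of a parametric elliptic functional on a compact $3$-manifold are bounded linearly by its topology. The only hypothesis is a Poincar\'e inequality on those stable surfaces that are critical for both orientations. Under it we obtain the compactness theorems of White and Aiex--Hong with no area or length assumption. The hypothesis holds for a generic functional, for capillary surfaces with non-right contact angle in any Euclidean container, and for every smooth elliptic norm in a strictly convex body. The last case gives the anisotropic Fraser--Li theorem.
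\end{abstract}

\maketitle

\section{Introduction}

A drop $\Omega$ in a container $N$ is at rest when it is a critical point of an energy
\[
E(\Omega)=\int_\Sigma F(x,\nu)+\int_\Omega h .
\]
Here $\Sigma$ is the relative boundary of $\Omega$, $\nu$ is its outer normal and $F$ is an elliptic integrand, not necessarily even. We call such a smooth embedded $\Sigma$ an \emph{$E$-boundary}. This class contains minimal and constant mean curvature (CMC) surfaces, closed or with free or capillary boundary, and their anisotropic versions. We write $|\Sigma|$ for the area, $|\partial\Sigma|$ for the boundary length, and
\[
\tau(\Sigma)=1+g+r,
\]
where $g$ is the total genus and $r$ is the number of boundary components.

Embedded minimal surfaces with bounded $\tau$ form a compact set when $N$ is closed with $\mathrm{Ric}>0$, by Choi--Schoen \cite{CS}. The same holds with free boundary when $\mathrm{Ric}\ge0$ and $\partial N$ is strictly convex, by Fraser--Li \cite{FL}. Both proofs get an area bound from an eigenvalue estimate in the style of Choi--Wang \cite{CW}, which is special to the area functional.

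For other functionals the area bound has usually been a hypothesis. This is so in White's theorem for elliptic integrands \cite{W1}, in Sun's for closed CMC surfaces \cite{Su}, and in that of Aiex--Hong \cite{AH} for free boundary CMC surfaces. Aiex and Hong also assume a length bound, for lack of a Steklov estimate, and they leave open whether a minimal limit has boundedly many sheets. For closed surfaces of non-zero constant mean curvature, Meeks--Tinaglia \cite{MT} bound the area by the genus in flat tori, and Bourni--Sharp--Tinaglia \cite{BST} bound it by the index. Anisotropic surfaces lack even a monotonicity formula \cite{Al}, and recent compactness theorems for them assume mass bounds \cite{JZ}.

Our goal is to derive the area bound from the topology for general $E$. Some condition is needed. Flat $3$-tori contain minimal surfaces of genus three with arbitrarily large area \cite{T}, and helicoids give free boundary minimal annuli of arbitrarily large area in $D^2\times S^1$. Sheets can pile up along a stable surface. Since consecutive sheets of a boundary have opposite normals, that surface should also be \emph{reversible}, that is, stationary for both choices of normal. This suggests the following condition.

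\medskip
\noindent\textbf{(P)} \emph{There is $\lambda>0$ such that every stable reversible surface $S$ satisfies}
\[
\lambda\int_S f^2\le\int_S|\nabla f|^2\qquad\text{\emph{for all compactly supported Lipschitz} } f.
\]
Here $S$ need not be complete and $f$ need not vanish on $\partial S\subset\partial N$. The condition is often vacuous, because often no reversible surface exists.

\begin{theorem}\label{area}
Let $N$ be a compact orientable $3$-manifold, with or without boundary, and let $E$ be an elliptic functional satisfying \textup{(P)}. There are a constant $C$ and a $C^\infty$ neighbourhood $\mathcal U$ of $E$ such that, for all $E'\in\mathcal U$, every $E'$-boundary satisfies
\[
|\Sigma|+|\partial\Sigma|+\int_\Sigma|A|^2\le C\,\tau(\Sigma).
\]
\end{theorem}

Call $E$ \emph{even} if $F(x,-\nu)=F(x,\nu)$ and $h=0$.

\begin{theorem}\label{compact}
Let $N$ and $E$ be as above, let $E_j\to E$ smoothly, and let $\Sigma_j$ be $E_j$-boundaries with $\tau(\Sigma_j)$ bounded. Then a subsequence converges smoothly, away from a finite set $\Gamma$, to a compact smoothly immersed stationary surface $S$. Moreover:
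\begin{enumerate}[(a)]
\item The multiplicity is at most two, and two sheets can coincide on an open set only if that set is reversible.
\item At each point of $\Gamma$, either $S$ touches itself or its interior touches $\partial N$.
\item If all $E_j$ are even and the interior of $S$ avoids $\partial N$, then $S$ is embedded and the convergence is smooth everywhere, with multiplicity one.
\end{enumerate}
\end{theorem}

We turn to the cases in which (P) holds. Let $F_0$ be a smooth elliptic norm on $\R^3$ and $N\subset\R^3$ a smooth compact domain. For constants $h\in\R$ and $|\sigma|<\min_{S^2}F_0$, consider the capillary energy
\begin{equation}\label{cap}
\int_\Sigma F_0(\nu)+h\,\mathrm{vol}(\Omega)+\sigma\,|\Omega\cap\partial N| .
\end{equation}
For the Euclidean norm, its critical points are the CMC surfaces with contact angle $\arccos(-\sigma)$.

\begin{theorem}\label{euclid}
\begin{enumerate}[(a)]
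\item If $(h,\sigma)\ne(0,0)$, then \eqref{cap} satisfies \textup{(P)} in every such $N$. If $\sigma\neq0$, its critical boundaries satisfy the stronger bound
\[
|\Sigma|+|\partial\Sigma|\le C\sqrt{\tau(\Sigma)}.
\]
\item If $\partial N$ is strictly convex, then \textup{(P)} holds for all $(h,\sigma)$. The connected embedded free boundary $F_0$-minimal surfaces of any fixed topological type form a compact set in the $C^\infty$ topology.
\end{enumerate}
\end{theorem}

Strict convexity means that the second fundamental form is positive definite. The norm is not assumed close to the Euclidean one.

\begin{theorem}\label{riem}
Let $N$ be a compact connected orientable Riemannian $3$-manifold.
\begin{enumerate}[(a)]
\item A generic elliptic functional on $N$ satisfies \textup{(P)}. Hence the estimate of Theorem \ref{area} holds, locally uniformly, on an open dense set of functionals.
\item The energy \eqref{cap} with $F_0(\nu)=|\nu|$ satisfies \textup{(P)} in each of these cases:
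\begin{enumerate}[(i)]
\item $h\neq0$;
\item $\sigma\ne0$, $\partial N$ is non-empty and strictly mean convex, and $N$ contains no closed embedded minimal surface;
\item $\mathrm{Ric}\ge0$ and $\partial N$ is non-empty and strictly convex;
\item $N$ is closed and $\mathrm{Ric}>0$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Thus the area bounds of \cite{CW,FL} survive every small perturbation of the functional. Under the hypotheses of Fraser--Li, the area and length assumptions of \cite{AH} can be dropped, at every contact angle, and a minimal limit has at most two sheets.

Let us describe the proof of Theorem \ref{area}. Suppose the area is much larger than $\tau$. By Gauss--Bonnet, $|A|^2$ is bounded on average. We show that the region of high curvature then has small capacity, by counting critical points of distance functions as Chern and Lashof \cite{CL} did for height functions. This replaces the monotonicity formula. A separator theorem for graphs of small genus cuts the rest of the surface into many pieces of bounded geometry, each carrying a function with small Rayleigh quotient. Two pieces must nearly coincide, and embeddedness makes their common limit stable and reversible. This contradicts (P).

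That two disjoint sheets produce a positive Jacobi field is a standard idea; see \cite{Sh}. Related uses of planarity and of decompositions by scale appear in \cite{BS} and \cite{So}. The passage from area bounds to compactness follows the plan of \cite{W1,AH}.

Section 2 fixes notation. Section 3 contains the curvature estimates and Section 4 the area and length bounds. We remove isolated singularities in Section 5 and prove Theorem \ref{compact} in Section 6. Section 7 verifies (P).

\section{Preliminaries}

Fix a Riemannian metric on $N$, and extend all data to a slightly larger manifold. Let $n$ be the outer unit normal of $\partial N$. Ambient balls are written $B_t$ and intrinsic balls $B^S_t$. We put $\K(U)=\int_U|A|^2$.

\begin{definition}
An \emph{elliptic functional} is a pair $E=(F,h)$. Here $h\in C^\infty(N)$, and $F(x,\nu)$ is smooth, positive and positively $1$-homogeneous on $TN\setminus0$, with $D^2_\nu F>0$ on $\nu^\perp$.
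\end{definition}

A \emph{surface} $S$ is smoothly immersed in $N$, has a unit normal $\nu$, and meets $\partial N$ transversally along $\partial S\subset\partial N$. It may be incomplete, and its interior may touch $\partial N$. Put $A=\nabla\nu$ and $\xi=D_\nu F(x,\nu)$, and let $\eta$ be the outer conormal. We call $S$ \emph{stationary} if it satisfies the Euler--Lagrange equations
\begin{equation}\label{EL}
\tr(D^2_\nu F\circ A)=b(x,\nu)\ \text{ on }S,\qquad \langle\xi,n\rangle=0\ \text{ on }\partial S,
\end{equation}
where $b=-h-\dv_xD_\nu F$. The first equation says that, for vector fields $X$ with compact support on $S$,
\begin{equation}\label{first}
\int_S F\dv X-\langle\nabla_\xi X,\nu\rangle+D_xF(X)+h\langle X,\nu\rangle=\int_{\partial S}\langle X,\mu\rangle,
\end{equation}
where $\mu=F\eta-\langle\xi,\eta\rangle\nu$. Only tangential derivatives of $X$ enter the integrand.

An \emph{$E$-boundary} is a compact embedded stationary surface $\Sigma$ with $\Sigma\cap\partial N=\partial\Sigma$ that bounds a relatively open set $\Omega\subset N$, with $\nu$ pointing out of $\Omega$. It need not be connected.

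For a unit vector $\bar\nu\in T_x\partial N$, the function $t\mapsto F(x,\bar\nu+tn)$ has exactly one critical point. So the boundary condition reads
\begin{equation}\label{angle}
\nu=\sin\vartheta\,\bar\nu+\cos\vartheta\,n,\qquad \vartheta=\vartheta(x,\bar\nu)\in(0,\pi),
\end{equation}
where $\bar\nu$ is the normal of $\partial S$ in $\partial N$ and $\vartheta$ is a smooth function. Then $\eta=\sin\vartheta\,n-\cos\vartheta\,\bar\nu$ and $\mu=Fn/\sin\vartheta$.

The metric is only auxiliary. Changing it preserves the class of functionals and condition (P), and changes area, length and $1+|A|$ by bounded factors. Stretching it by a factor $\Lambda$ in the direction normal to $\partial N$ divides $\cot\vartheta$ by $\Lambda$. In Sections 3 and 4 we may therefore assume
\begin{equation}\label{steep}
|\cos\vartheta|\le\delta_0,
\end{equation}
where $\delta_0\le\frac12$ is an absolute constant chosen in Proposition \ref{weak}.

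We use the following \emph{graph coordinates} over a relatively compact part of a stationary surface $S$. Extend the immersion to a local diffeomorphism $(y,z)\mapsto\Phi(y,z)$ on $S\times(-\delta,\delta)$, with $\langle\partial_z,\nu\rangle>0$ and $\Phi(\partial S\times(-\delta,\delta))\subset\partial N$. On graphs with upward normal, $E$ becomes $\int L(y,u,Du)$, with $L(y,z,p)$ strictly convex in $p$. Equations \eqref{EL} become
\[
M[u]:=\dv L_p-L_z=0,\qquad B[u]:=\langle L_p,\eta\rangle=0 .
\]
Graphs with downward normal give $\check L,\check M,\check B$ of the same form. We call $S$ \emph{stable} if the second variation of $\int L$ at $0$ is non-negative on compactly supported functions, which need not vanish on $\partial S$. It is \emph{reversible} if also $\check M[0]=0$ and $\check B[0]=0$.

Constants $c,C$ depend on $N$ and $E$, and are uniform for functionals near $E$. The next lemma is the usual graphical description, combined with Schauder estimates for the oblique problem $M=B=0$; see \cite{GT,Li}.

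\begin{lemma}\label{schauder}
There are $r_0>0$ and an absolute constant $c_0\in(0,1)$ with the following property. Suppose $S$ is stationary, $t\le r_0$, the ball $B_t^S(x)$ is relatively compact, and $|A|\le1/t$ on it. Then $B^S_{c_0t}(x)$ lies in a graph of small slope over a disk or half-disk, and $|\nabla^kA|\le C_kt^{-1-k}$ there.
\end{lemma}

\section{Curvature estimates}

In this section $\Sigma$ is an $E$-boundary.

\begin{lemma}\label{GB}
We have $|\partial\Sigma|\le C|\Sigma|$ and $\K(\Sigma)\le C(\tau(\Sigma)+|\Sigma|)$.
\end{lemma}

\begin{proof}
The first bound is \eqref{first} for a fixed extension $X$ of $n$.

In terms of principal curvatures, \eqref{EL} reads $a_1k_1+a_2k_2=b$ with $c\le a_i\le C$. Squaring and dividing by $a_1a_2$ gives
\begin{equation}\label{qc}
c|A|^2\le-\det A+C .
\end{equation}
The geodesic curvature of $\partial\Sigma$ in $\Sigma$ is $\cos\vartheta\,\bar k+O(1)$, where $\bar k$ is its geodesic curvature in $\partial N$ with respect to $\bar\nu$. By Gauss--Bonnet it suffices to show that
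\[
\Big|\int_{\partial\Sigma}\cos\vartheta\,\bar k\Big|\le C(r+|\partial\Sigma|).
\]

On the unit tangent bundle of $\partial N$, write $\cos\vartheta=a(x)+\partial_\varphi\Psi$, where $\varphi$ is the fibre angle and $a$ is the fibre average. The derivative of $\Psi(x,\bar\nu)$ along $\partial\Sigma$ is $\pm\bar k\,\partial_\varphi\Psi+O(1)$. So the term $\partial_\varphi\Psi$ contributes $O(|\partial\Sigma|)$.

By a partition of unity, we may assume that $a$ is supported in $(0,1)^2$, in a chart containing $[0,2]^2$. For $R=[z_1,z_1']\times[z_2,z_2']$ we have
\[
a(y)=\int_{[1,2]^2}\int_{[0,1]^2}\partial_1\partial_2a(z)\,1_R(y)\,dz\,dz' .
\]
For almost every $R$, each component of $\partial\Sigma\cap R$ is a simple closed curve or a simple arc with ends on $\partial R$. It cuts off a disk, so $|\int\bar k|\le C$ on it by Gauss--Bonnet in $\partial N$. There are at most $r$ closed curves. By the coarea formula, the average number of arcs is at most $C|\partial\Sigma|$.
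\end{proof}

Define the \emph{curvature scale}
\[
s(x)=\sup\{t\le r_0:\ |A|\le1/t\text{ on }B^\Sigma_t(x)\}.
\]
It is positive and $1$-Lipschitz for the intrinsic distance.

\begin{lemma}\label{eps}
There is $\varepsilon_0>0$ such that $\K(B^\Sigma_{4s(x)}(x))\ge\varepsilon_0$ whenever $s(x)<r_0/2$.
\end{lemma}

\begin{proof}
Write $s=s(x)$. Some point of $B_{2s}^\Sigma(x)$ has $|A|>1/(2s)$. So the maximum of $(4s-\dist_\Sigma(x,y))|A|(y)$ exceeds $1$. Let $y$ attain it and put $k=|A|(y)$. Then $B^\Sigma_{1/(2k)}(y)\subset B^\Sigma_{4s}(x)$, and $|A|\le2k$ on the smaller ball. By Lemma \ref{schauder}, $|A|\ge k/2$ on a subset of it of area at least $ck^{-2}$.
\end{proof}

Many sheets may emerge from one point of high curvature, as in a helicoid. The next estimate shows that they are paid for by total curvature.

\begin{proposition}\label{weak}
There is $t_0>0$ such that $|\{s<t\}|\le Ct^2\,\K(\Sigma)$ for all $t\le t_0$.
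\end{proposition}

\begin{proof}
Let $x_1,\dots,x_m$ be a maximal subset of $\{t\le s\le2t\}$ with mutual intrinsic distances at least $c_0t$. Then $|\{t\le s\le 2t\}|\le Cmt^2$. We prove that $m\le C\K(\Sigma)$; the proposition follows by summing over dyadic scales.

The balls $P_i=B^\Sigma_{c_0t/2}(x_i)$ are disjoint graphs. Each contains a disk of radius comparable to $t$ that avoids $\partial\Sigma$. The normal tube over this disk contains an ambient ball $D_i\subset N$ of radius $c_1t$, at distance at least $c_1t$ from $\partial N$. Every point of $D_i$ has the form $\exp_y(z\nu)$ with $y\in P_i\setminus\partial\Sigma$ and $|z|\le t$. For small $t_0$ the constant $c_1$ is absolute, since only $|A|\le1/t$ and $|\cos\vartheta|\le\frac12$ are involved. We fix $\delta_0=c_1/100$.

Let $q\in\bigcup D_i$ be a regular value of the normal exponential map, and put $f=\frac12\dist(q,\cdot)^2$. The critical points of $f$ on $\Sigma\cap B_{12t}(q)$ are non-degenerate. Let $\omega(q)$ be the number of saddles among them.

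\begin{claim}
$\#\{i:q\in D_i\}\le2\varepsilon_0^{-1}\K(\Sigma\cap B_{12t}(q))+2\omega(q)$.
\end{claim}

Choose $R\in(11t,12t)$ with $\partial B_R(q)$ transversal to $\Sigma$ and $\partial\Sigma$. On $\partial\Sigma\cap \overline B_R(q)$ we have
\[
\langle\nabla f,n\rangle\ge c_1t/2,\qquad|\nabla f|\le12t,\qquad|\eta-n|\le2\delta_0,
\]
the last by \eqref{steep}. Hence $\langle\nabla f,\eta\rangle>0$. So $\nabla^\Sigma f$ points outward along the whole boundary of each component $U$ of $\Sigma\cap\overline B_R(q)$. By Poincar\'e--Hopf, the number of critical points in $U$ is $\chi(U)$ plus twice the number of saddles in $U$, and $\chi(U)\le2$.

If $q\in D_i$, then $P_i$ contains a critical point. The component $U$ through that point contains $B^\Sigma_{8t}(x_i)$, so $\K(U)\ge\varepsilon_0$ by Lemma \ref{eps}. Summing over such components proves the claim.

\medskip
At a saddle, $12t|A|\ge\frac12$, because the ambient Hessian of $f$ is at least $\frac12$. At such points the Jacobian of the normal exponential map is at most $C(1+t|A|)^2\le Ct^2|A|^2$. The area formula gives $\int\omega(q)\,dq\le Ct^3\K(\Sigma)$. Integrating the claim over $q$ now yields $mt^3\le Ct^3\K(\Sigma)$.
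\end{proof}

\section{Area and length bounds}

\begin{lemma}\label{sheets}
Let $E_j\to E$, let $\Sigma_j$ be $E_j$-boundaries, and let $S$ be a connected stationary surface. Suppose that, in graph coordinates, $\Sigma_j$ contains the graphs of functions $u_j<u_j'$ that tend to $0$ smoothly on compact subsets of $S$. Suppose also that both graphs have upward normal, or that all $E_j$ are even. Then $S$ is stable and reversible.
\end{lemma}

\begin{proof}
Put $w=u_j'-u_j>0$. Let $Q_j$ be the average, over $0\le t\le1$, of the second variations of $E_j$ at $u_j+tw$. It has the form
\[
Q_j(\phi,\psi)=\int a_j(\nabla\phi,\nabla\psi)+\langle b_j,\nabla(\phi\psi)\rangle+c_j\phi\psi,\qquad a_j>0 .
\]
Both graphs are critical points of the same functional, so $Q_j(w,\cdot)=0$. Hence
\[
Q_j(\psi,\psi)=Q_j(w,\psi^2/w)+\int w^2a_j\big(\nabla(\psi/w),\nabla(\psi/w)\big)\ge0 .
\]
Letting $j\to\infty$ shows that $S$ is stable. In the even case reversibility is automatic.

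Otherwise, points just above the lower graph lie outside $\Omega_j$, and points just below the upper graph lie inside. The vertical segments between the graphs stay in $N$. Therefore
\[
v_j(y)=\min\{z>u_j(y):\Phi(y,z)\in\Sigma_j\}
\]
satisfies $u_j<v_j<u_j'$. This function is lower semicontinuous and tends to $0$ locally uniformly. We have no curvature bound on this part of $\Sigma_j$, so we use a viscosity argument.

Let $\psi$ be smooth, with a strict local maximum $\psi(y_0)=0$. Then $v_j-\psi$ has local minima, with values $m_j\to0$, at points $y_j\to y_0$. Near $(y_j,v_j(y_j))$ the surface $\Sigma_j$ lies above the graph of $\psi+m_j$ and touches it. So it is itself a graph there; at a boundary point this uses transversality to $\partial N$. Its normal is downward, because the points just below it are outside $\Omega_j$. It follows that
\[
\check M_j[\psi+m_j](y_j)\le0\ \text{ if }y_j\notin\partial S,\qquad \check B_j[\psi+m_j](y_j)\ge0\ \text{ if }y_j\in\partial S .
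\]

For interior $y_0$, take $\psi=-|y-y_0|^4$ to get $\check M[0]\le0$. For $y_0\in\partial S$, take
\[
\psi=-\varepsilon d+Kd^2-|y-y_0|^4,\qquad d=\dist(\cdot,\partial S),
\]
with $K$ so large that $\check M[\psi](y_0)>0$. Then $y_j\in\partial S$ for large $j$, so $\check B[\psi](y_0)\ge0$. Letting $\varepsilon\to0$ gives $\check B[0]\ge0$. The highest point of $\Sigma_j$ below $u_j'$ gives the opposite inequalities in the same way.
\end{proof}

We need the following extension of the Lipton--Tarjan separator theorem.

\begin{theorem}[Aleksandrov--Djidjev \cite{AD}]\label{sep}
Let $G$ be a graph with $k$ vertices embedded in an orientable surface of genus $g$, and let $m\ge1$. One can delete at most $C\sqrt{(g+k/m)k}$ vertices so that every remaining component has at most $m$ vertices. The constant $C$ is absolute.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{area}]
By Lemma \ref{GB} it suffices to bound the area. Suppose this fails. Then there are $E_j\to E$ and $E_j$-boundaries $\Sigma_j$ whose areas $\alpha_j$ satisfy $\tau(\Sigma_j)=o(\alpha_j)$. Lemma \ref{GB} and Proposition \ref{weak} give $|\{s<t\}|\le Ct^2\alpha_j$.

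Let $\phi$ be $0$ where $s\le\varepsilon^2$, $1$ where $s\ge\varepsilon$, and affine in $\log s$ in between. Summing over dyadic scales,
\[
\int|\nabla\phi|^2\le\frac1{|\log\varepsilon|^2}\int_{\{\varepsilon^2<s<\varepsilon\}}s^{-2}\le\frac{C\alpha_j}{|\log\varepsilon|}.
\]
Fix $\varepsilon$ so small that $\int\phi^2\ge\frac34\alpha_j$ and $\int|\nabla\phi|^2\le\frac\lambda{32}\alpha_j$. From now on constants may depend on $\varepsilon$. Put $\rho=c_0\varepsilon^2/100$.

\begin{claim}
There is a Lipschitz function $f$ on $\Sigma_j$, with $0\le f\le\phi$ and uniformly bounded gradient, such that
\[
\int f^2\ge\tfrac12\alpha_j,\qquad\int|\nabla f|^2\le\tfrac\lambda8\alpha_j
\]
for large $j$. Moreover, the components of the intrinsic $\rho$-neighbourhood of its support have uniformly bounded area.
\end{claim}

By Lemma \ref{schauder}, we can cover $\{s\ge\varepsilon^2/2\}$ by at most $C\alpha_j$ coordinate disks and half-disks of diameter at most $\rho$, each meeting boundedly many others. Choose their radii successively using the coarea formula, so that each boundary curve crosses the others transversally in boundedly many points. These curves cut the union of the disks into at most $C\alpha_j$ connected cells.

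Join two cells when they share an arc. The resulting graph embeds in $\Sigma_j$, hence in a connected surface of genus $o(\alpha_j)$. Apply Theorem \ref{sep}, and let $Z$ be the union of the deleted cells. The $3\rho$-neighbourhood of $Z$ has area at most $C(m^{-1/2}+o(1))\alpha_j$.

Let $\psi$ be a $\rho^{-1}$-Lipschitz cutoff that is $0$ within distance $2\rho$ of $Z$ and $1$ beyond distance $3\rho$. For a large fixed $m$, the function $f=\phi\psi$ satisfies the two inequalities. A component of the $\rho$-neighbourhood of its support lies in $\{s>\varepsilon^2/2\}$ and avoids $\overline Z$. So it meets at most $m$ cells. This proves the claim.

\medskip
Call these components \emph{pieces}. Each contains a ball of radius $\rho$, so there are at most $C_1\alpha_j$ of them. Discard the pieces $V$ that fail one of
\begin{equation}\label{piece}
\int_V|\nabla f|^2\le\frac\lambda2\int_Vf^2,\qquad\int_Vf^2\ge\frac1{8C_1}.
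\end{equation}
They carry at most $\frac14\alpha_j+\frac18\alpha_j$ of $\int f^2$. The remaining pieces carry at least $\frac18\alpha_j$ and have bounded area, so their number tends to infinity.

In each remaining piece, the $\rho/2$-neighbourhood of the support of $f$ is covered by boundedly many graph charts. The charts, their transition maps and the normal have uniform $C^k$ bounds for every $k$, and $f$ is uniformly Lipschitz. By Arzel\`a--Ascoli these data range in a precompact metric space. By the pigeonhole principle, and after passing to a subsequence, we find two different pieces $V_j,V_j'\subset\Sigma_j$ whose data have the same limit.

This limit is a stationary surface $S$ with a compactly supported Lipschitz function $f$. By lower semicontinuity, \eqref{piece} holds on $S$. Pass to a component of $S$ on which $f\ne0$ and the first inequality of \eqref{piece} holds. Over compact subsets of it, $V_j$ and $V_j'$ are graphs with upward normal. The graphs never meet, because $\Sigma_j$ is embedded. By Lemma \ref{sheets} this component is stable and reversible, which contradicts (P).
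\end{proof}

When the boundary condition alone detects the orientation, the length obeys a better bound.

\begin{proposition}\label{length}
Suppose there is no $x\in\partial N$ at which two opposite unit vectors both satisfy the boundary condition in \eqref{EL}. Then every $E$-boundary satisfies $|\partial\Sigma|\le C(1+\sqrt{\K(\Sigma)})$.
\end{proposition}

\begin{proof}
We first show that, for some $c,t_1>0$ and all $x\in\partial\Sigma$ and $t\le t_1$,
\begin{equation}\label{few}
\K(\Sigma\cap B_{10t}(x))<\varepsilon_0\quad\Longrightarrow\quad|\partial\Sigma\cap B_{ct}(x)|\le Ct .
\end{equation}
By Lemma \ref{eps}, $s\ge t$ on $\Sigma\cap B_{2t}(x)$. So near $x$ the curve $\partial\Sigma$ consists of disjoint arcs of curvature at most $C/t$. It suffices to show that at most two of them meet $B_{ct}(x)$.

If not, let $c,t\to0$, choose three consecutive arcs near $x$, and rescale by $1/t$. Their sheets converge to three surfaces with a common boundary point. These do not cross, so their tangent half-planes have a common edge and are weakly ordered. Since the arcs bound $\Omega\cap\partial N$, their normals $\bar\nu$ alternate. By \eqref{angle} the first and third half-planes agree. The second then agrees with them and has the opposite normal, contrary to the hypothesis. This proves \eqref{few}.

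For $k\ge1$ let $t_k=2^{1-k}t_1$ and
\[
X_k=\{x\in\partial\Sigma:\K(\Sigma\cap B_{10t_k}(x))\ge\varepsilon_0\}.
\]
These sets decrease and are eventually empty. A maximal $ct_{k+1}$-separated subset of $X_k\setminus X_{k+1}$ has at most $C4^k$ points, since it lies in $\partial N$. It also has at most $C\K(\Sigma)$ points, by bounded overlap. Hence \eqref{few} gives
\[
|\partial\Sigma|\le C+C\sum_k2^{-k}\min\{4^k,\K(\Sigma)\}\le C\big(1+\sqrt{\K(\Sigma)}\big).\qedhere
\]
\end{proof}

\section{Removable singularities}

The description of the ends below follows White \cite{W1}. For uniqueness of the tangent plane we use the decay argument for quasiconformal Gauss maps, as in \cite{Si}, adapted to the boundary condition \eqref{angle}.

\begin{theorem}\label{remove}
Let $S$ be a stationary surface, properly immersed in a punctured neighbourhood of $p\in N$, with finite area and $\K(S)<\infty$. Suppose that on each compact subset of $S$ the immersion is a smooth limit of embeddings. Then $S$ extends to a smooth stationary immersion by adding finitely many points over $p$.
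\end{theorem}

\begin{proof}
Take coordinates centred and orthonormal at $p$, in which $\partial N$ is flat if $p\in\partial N$. Use their Euclidean metric. The proof of Lemma \ref{eps} gives $s(x)\ge c|x|$ near $0$. Hence $|\nabla A|\le C|x|^{-2}$, and therefore
\begin{equation}\label{interp}
(|x||A|(x))^4\le C\,\K\big(B^S_{|x|/2}(x)\big)\longrightarrow0\quad\text{as }x\to0 .
\end{equation}

\begin{claim}
$S$ has finitely many ends at $0$. For small $t$, each meets $\partial B_t$ in one curve $\gamma_t$, which after rescaling is close to a half great circle or to a great circle traversed once.
\end{claim}

By \eqref{interp}, $|x|^2$ is strictly convex near $0$, both on $S$ and along $\partial S$. By Morse theory, components of $S\cap B_t$ are born at local minima as $t$ grows, and they never merge. By properness there are finitely many components. Those containing a local minimum stay away from $0$. The others are the ends.

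Rescale an end about points $x_i\to0$ by $1/|x_i|$. The limit is a plane or half-plane, possibly covered away from the origin. It contains the origin, since otherwise $|x|$ would have a local minimum on the end. Thus $|\nabla|x||\to1$ on the end and on its boundary. So $\gamma_t$ is connected, and the geodesic curvature of $\gamma_t/t$ in the unit sphere tends to $0$.

If $\gamma_t$ is an arc, rescaling at an endpoint shows that it is close to a half great circle. If it is closed, it is a $C^2$ limit of simple closed curves on the sphere. Distinct great circles cross transversally, so such a curve stays near a single great circle. Being simple, it goes around once. This proves the claim.

\medskip
Fix an end. Let $U_t$ be its part in $B_t$, and put $e(t)=\K(U_t)$.

\begin{claim}
$e(t)\le Ct^\beta$ for some $\beta\in(0,1)$.
\end{claim}

The integral of $\det A$ is the signed area of the Gauss image. Put $\ell(t)=\int_{\gamma_t}|A|$. Then $\ell(t)\to0$ by \eqref{interp}, and $\ell(t)^2\le Cte'(t)$ by Cauchy--Schwarz.

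Suppose $\gamma_t$ is closed. The short loop $\nu(\gamma_t)$ encloses a small signed area $a(t)=O(\ell(t)^2)$. By Stokes' theorem, $\int_{U_t\setminus U_{t'}}\det A=a(t)-a(t')$ for $t'$ near $t$, and hence for all $t'<t$. So $|\int_{U_t}\det A|\le C\ell(t)^2$.

Suppose $\gamma_t$ is an arc. Let $\varphi$ be the longitude on $S^2$ about the axis $n$, and put
\[
\zeta=\big(\cos\vartheta(0,\varphi)-\langle\nu,n\rangle\big)\,d\varphi .
\]
Up to sign, this is a primitive of the area form away from the poles, and $\nu$ stays away from the poles. By \eqref{angle} its coefficient is $O(|x|)$ along $\partial S$, and hence $O(t+\ell(t))$ along $\gamma_t$. Stokes' theorem and \eqref{interp} give $|\int_{U_t}\det A|\le Ct+C\ell(t)^2$.

In both cases \eqref{qc} yields $e\le Cte'+Ct$, with $C\ge2$. Then $\tilde e=e+Ct$ satisfies $\tilde e\le Ct\tilde e'$, which proves the claim.

\medskip
Now \eqref{interp} gives $|A|\le C|x|^{\beta/4-1}$. So the normal converges at a H\"older rate. By Claim 1, the end is a $C^{1,\beta/4}$ graph over a punctured disk or half-disk; in the second case we project along a direction tangent to $\partial N$. Since its gradient is bounded, the graph function is a weak solution across the puncture. By elliptic regularity it is smooth.
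\end{proof}

\section{Compactness Theorem}

\begin{proof}[Proof of Theorem \ref{compact}]
By Theorem \ref{area}, the areas and total curvatures are bounded. Pass to a subsequence along which the measures $|A|^2\,d\mathrm{area}$ converge. Let $\Gamma$ be the finite set of atoms of the limit with mass at least $\varepsilon_0$.

By Lemma \ref{eps}, the curvature scale is bounded below on compact subsets of $N\setminus\Gamma$. There $\Sigma_j$ consists locally of boundedly many graphs with uniform estimates. So a subsequence converges to a proper immersion into $N\setminus\Gamma$. We keep the limits of distinct sheets distinct in the domain of this immersion, even when their images agree. By Theorem \ref{remove}, it extends to a compact stationary surface $S$.

\begin{claim}
No two sheets of $S$ coincide on an open set with the same normal. If all $E_j$ are even, no two sheets coincide on an open set at all.
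\end{claim}

Otherwise, consider the pairs of distinct points of $S$ at which the germs agree in this way. By unique continuation they form a compact surface, which covers some components of $S$. Take a component of it and remove the finitely many points over $\Gamma$. Over compact subsets of what remains, $\Sigma_j$ contains two disjoint graphs. By Lemma \ref{sheets} this punctured surface is stable and reversible. Logarithmic cutoffs at the punctures then contradict (P). This proves the claim, and (a) follows.

\medskip
Every point of $\Gamma$ lies on $S$. Otherwise components of $\Sigma_j$ would shrink to it. Applying \eqref{first} on such a component to the position field of coordinates adapted to $\partial N$ would give $\int(2F+o(1))=0$, which is impossible. So (b) follows from the next claim.

\begin{claim}
Suppose $p$ has exactly one preimage in $S$, and that it lies in $\partial S$ if $p\in\partial N$. Then the convergence is smooth near $p$.
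\end{claim}

We use a foliation as in \cite{W1}, with a Robin condition in order to avoid corners. Let $D\subset S$ be a small closed disk around $p$, or a half-disk with rounded corners if $p\in\partial S$. In graph coordinates over $D$, the surface $\Sigma_j$ has height $o(1)$. Outside a much smaller neighbourhood $D'$ of $p$, it is the graph of a function $u_j$ that tends smoothly to $0$.

Choose a smooth function $\chi\ge0$ on $\partial D$ that vanishes near $D'$ and is positive on the closure of $\partial D\setminus\partial S$. Consider the problem
\[
M_j[v]=0\ \text{ in }D,\qquad B_j[v]+\chi\,(v-u_j-t)=B_j[u_j]\ \text{ on }\partial D,
\]
where $B_j$ is taken with the conormal of $D$. The right side vanishes on $\partial S$, so we extend it by $0$ near $p$.

Take $D$ small and scale $\chi$ like $1/\operatorname{diam}D$. The limiting linearized problem is then a small perturbation of a Robin problem for an operator with constant coefficients. So it is invertible, and $\partial_tv$ is close to $1$. The implicit function theorem gives $\delta>0$ and, for large $j$, solutions $v_j^t$ for $|t|\le\delta$. They increase with $t$, their graphs foliate a region containing the part of $\Sigma_j$ over $D$, and $v_j^0\to0$ smoothly.

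Let $t$ be the largest value for which the graph of $v=v_j^t$ meets $\Sigma_j$, and suppose $t>0$. The region above this graph lies outside $\Omega_j$. So at a contact point $\Sigma_j$ is a graph with upward normal. By the strong maximum principle and the Hopf lemma, there is a contact point on $\partial D$ with $\chi>0$. At that point $v-u_j$ attains its minimum $0$, so $B_j[v]\le B_j[u_j]$. But the boundary condition gives $B_j[v]=B_j[u_j]+\chi t$, a contradiction.

The same argument applies from below. Thus $\Sigma_j$ is the graph of $v_j^0$ over $D$, which proves the claim.

\medskip
For (c), suppose two sheets of $S$ meet. They are limits of disjoint sheets, so they do not cross, and they are therefore tangent and ordered. At a boundary point, tangency follows from \eqref{angle} and evenness. Both sheets solve the same equation, so they coincide by the maximum principle. This contradicts Claim 1. Hence $S$ is embedded, and $\Gamma$ is empty by (b).
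\end{proof}

\section{Applications}

We first put \eqref{cap} in our form. Let $Y$ be an extension of $n$ with $|Y|\le1$. By the divergence theorem, \eqref{cap} is the elliptic functional
\[
\big(F_0-\sigma\langle Y,\nu\rangle,\ h+\sigma\dv Y\big).
\]
With $\xi=DF_0(\nu)$, its equations are $\tr(D^2F_0\circ A)=-h$ and $\langle\xi,n\rangle=\sigma$. Both left sides change sign with $\nu$. Therefore:
\begin{itemize}
\item if $h\neq0$, there is no reversible surface;
\item if $h=0$, reversible surfaces are $F_0$-minimal, and they have empty boundary unless $\sigma=0$.
\end{itemize}
The same holds in a Riemannian manifold with $F_0=|\nu|$.

\begin{proof}[Proof of Theorem \ref{euclid}]
To prove (P) we may assume $h=0$. For an $F_0$-minimal surface $S$, apply \eqref{first} to $F_0$ and $X=f^2x$. The integrand is $2F_0f^2+O(|f||\nabla f|)$, so
\begin{equation}\label{poinc}
\int_Sf^2\le C\int_S|\nabla f|^2+C\int_{\partial S}f^2 .
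\end{equation}
This is (P) when $\sigma\neq0$.

Now let $\sigma\ne0$, with $h$ arbitrary. Proposition \ref{length} and Theorem \ref{area} give $|\partial\Sigma|\le C\sqrt\tau$. Taking $X=x$ gives
\[
2\int_\Sigma F_0\le C|\partial\Sigma|-h\int_\Sigma\langle x,\nu\rangle .
\]
The last integral is bounded, by the divergence theorem on $\Omega$. This proves (a).

For (b) it remains to treat $h=\sigma=0$. The field $X=f\xi$ is tangent to $\partial N$ along $\partial S$. In an orthonormal frame of $S$, the area vector of $x+tX$ is $\nu+tw+t^2\,\partial_1X\times\partial_2X$, where $w$ has tangential part $-F_0\nabla f$. So the second derivative of the energy along this family is
\[
\int_SF_0^2\,D^2F_0(\nabla f,\nabla f)+2F_0f^2\det(D^2F_0\circ A).
\]
The determinant is non-positive, because $D^2F_0\circ A$ has real eigenvalues and trace zero.

To keep the boundary on $\partial N$ we add an acceleration with normal component $-A^{\partial N}(X,X)$. By \eqref{first} it contributes
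\[
-\int_{\partial S}\frac{F_0}{\sin\vartheta}\,A^{\partial N}(\xi,\xi)f^2 .
\]
Thus stability implies $\int_{\partial S}f^2\le C\int_S|\nabla f|^2$, and \eqref{poinc} gives (P).

A connected properly embedded surface in a ball bounds a region. An $F_0$-minimal surface has $\det A\le0$, so its interior cannot touch the strictly convex $\partial N$. Theorem \ref{compact}(c) now gives smooth compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{riem}]
(a) The $7$-jets of surfaces in a $3$-manifold form a manifold of dimension $38$. On a reversible surface the $5$-jets of $M[u]$ and $\check M[u]$ vanish, which gives $42$ equations. Their left sides depend affinely on $F$ and can be varied freely. Indeed, by perturbing $F$ near $(x,\nu)$ we can locally add $zq(y)$ to $L$, for any polynomial $q$, without changing $\check L$. Perturbing near $(x,-\nu)$ does the same for $\check L$.

Apply parametric transversality on a countable family of compact sets of jets. For a residual set of functionals there is then no reversible surface, and (P) is vacuous.

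(b) Case (i) is vacuous, so assume $h=0$. In case (iv), stability gives $\int\mathrm{Ric}(\nu,\nu)f^2\le\int|\nabla f|^2$, which implies (P).

In case (iii), $N$ contains no closed embedded minimal surface \cite[Lemma 2.2]{FL}. So in both (ii) and (iii), $N$ has non-empty strictly mean convex boundary and contains no such surface. Under these hypotheses White \cite[Theorem 2.1]{W2} proves that $|U|\le C|\partial U|$ for all compact minimal surfaces $U$ in $N$. Applying this to the sets $\{f^2\ge t\}$ and integrating in $t$ gives \eqref{poinc}.

If $\sigma\neq0$, the boundary term in \eqref{poinc} is absent. If $\sigma=0$, we are in case (iii), and stability gives
\[
\int_{\partial S}A^{\partial N}(\nu,\nu)f^2\le\int_S|\nabla f|^2 .
\]
In either case (P) follows.
\end{proof}

\end{document}
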